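# Brownian motion on the stable gasket: the scaling limit of random walk on planar maps with large faces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that effective resistance and simple random walk on Boltzmann planar maps with large faces have a universal scaling limit throughout the dense phase $\alpha\in(1,3/2)$. The limit is a diffusion on the stable gasket. We deduce that the spectral dimension and displacement exponent of the infinite map exist almost surely. For $\alpha=7/6$, the universality class of critical percolation clusters on random maps, the spectral dimension lies in $[7/5,14/9)$.

## 1. Introduction

Archer [A] constructed Brownian motion on stable looptrees, which describe the boundaries of critical percolation clusters on random maps. She proposed this as a first step towards random walk on the whole cluster, whose conjectured limit is the $7/6$-stable map. Resistances in a looptree follow from the series and parallel laws. In a stable map there is no such formula, and even their order of magnitude was unknown.

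Give a rooted bipartite planar map the weight $\prod_f q_{\deg(f)/2}$. Throughout, $\mathbf q$ is critical and non-generic with exponent $\alpha\in(1,3/2)$ in the sense of [CMR]. Gaskets of dense critical $O(n)$ loop models are examples [Bu].

Let $\mathfrak M$ be the Boltzmann map, $\mathfrak M_n$ this map conditioned to have at least $n$ vertices, and $\mathfrak M_\infty$ the infinite local limit. Write $o$ for the root vertex, $d$ for graph distance, $R$ for effective resistance, and $\mathrm{vol}$ for normalised degree measure. Write $|G|$ and $e(G)$ for the numbers of vertices and edges of a map.

**Previous results.**

- Curien, Miermont and Riera [CMR], following [LGM], proved that the graph metric converges to the stable gasket $(\mathcal S_\alpha,D)$.
- Björnberg and Stefánsson [BS] proved that $\mathfrak M_\infty$ is recurrent.
- Curien and Marzouk [CM] bounded the displacement exponent by $1/3$ and asked for the true exponent. Their cut edges give the lower bound $3-2\alpha$ for resistance growth.
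- Bäumler and Hutchcroft [BH] proved that exponents for expected resistance exist in a class of exactly self-similar models.
- On Euclidean lattices, random walk on critical clusters is known to converge for planar site percolation [DMMY], using [MY], and in high dimensions [CCF].

**Theorem 1.** There are a constant $\zeta\in(3-2\alpha,1]$ and a random compact measured resistance metric space $(\mathcal G_\alpha,R,\mathrm{vol})$, both depending only on $\alpha$, with the following properties. For each $\mathbf q$ there is a sequence $\gamma_n$, regularly varying with index $\zeta/(2\alpha)$, such that:

1. $(\mathfrak M_n,R/\gamma_n,\mathrm{vol})\to(\mathcal G_\alpha,R,\mathrm{vol})$ in law for the Gromov–Hausdorff–Prokhorov (GHP) topology.
2. Jointly, the simple random walk $(Y_{\lfloor 2e(\mathfrak M_n)\gamma_nt\rfloor})_{t\ge0}$ converges to the diffusion associated with $(\mathcal G_\alpha,R,\mathrm{vol})$.
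3. The limit can be realised on the stable gasket, scaled by the limiting random size of $\mathfrak M_n$, so that almost surely $R(x,y)=D(x,y)^{\zeta+o(1)}$ uniformly as $D(x,y)\to0$. In particular $\mathcal G_\alpha$ is homeomorphic to $\mathcal S_\alpha$.

**Theorem 2.** Almost surely on $\mathfrak M_\infty$,
$$R(o,B(o,\rho)^c)=\rho^{\zeta+o(1)},\qquad p_{2n}(o,o)=n^{-\frac{2\alpha}{2\alpha+\zeta}+o(1)},\qquad \max_{k\le n}d(o,Y_k)=n^{\frac1{2\alpha+\zeta}+o(1)}.$$

Thus the displacement exponent is strictly less than $1/3$. The spectral dimension $4\alpha/(2\alpha+\zeta)$ is strictly greater than the Alexander–Orbach value $4/3$.

**Scope.** We do not compute $\zeta$, treat $\alpha\ge3/2$, or prove uniqueness of the joint law of $(D,R)$. Percolation clusters are Boltzmann maps with $\alpha=7/6$, but they are non-bipartite in [BCM], and [CR] allows slowly varying corrections. We cover their universality class and do not claim those two extensions.

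**Method.** Sections 3–5 estimate resistances in terms of an unknown function $r$. Sections 6–7 show that every point is surrounded, at most scales, by boundedly many long two-terminal strings. Section 8 deduces that such strings carry almost all the resistance. By the law of large numbers, the map then reduces to a finite network with one deterministic resistance per scale. Section 9 shows that the shape of this network is universal, and Rayleigh monotonicity completes the proof. The use of good annuli at many scales is inspired by [GM] and [MY].

**Conventions.** Put
$$a=\alpha+\tfrac12,\qquad b=2-a\in(0,\tfrac12).$$
Constants $c,C$ may change from line to line. We omit integer parts, and perimeters are even. $O(T^{-\infty})$ means $O(T^{-k})$ for every $k$. We represent a unit current flow as the mean of a random simple path along which the potential decreases.

## 2. Standard facts

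Lengths along a face are counted in *sides* of edges. Let $M_L$ be the Boltzmann disk whose unweighted outer face has degree $L$. Its boundary need not be simple. Let $W_L$ be its partition function and $\kappa=\lim W_L/W_{L+2}$. Put
$$w_L=\kappa^{L/2}W_L,\qquad g_k=\kappa^{1-k/2}q_{k/2},\qquad h(L)=L2^{-L}\tbinom{L}{L/2}\asymp\sqrt L .$$

**(F1)** [Cu, CM] We have $w_L\sim cL^{-a}$ and $\sum_{j\ge k}g_j\sim c'k^{1-a}$, where $c'/(\kappa c)$ depends only on $\alpha$. Also $\sum g_k+2\kappa\sum w_L=1$. The integral formula for $W_L$ shows that $w$ is non-increasing.

**(F2)** [Cu] *Peeling* a boundary side of $M_L$ deletes its edge. There are two outcomes:

- A face of degree $k$ is revealed, with probability $g_kw_{L+k-2}/w_L\le g_k$.
- The disk *splits* into disks of perimeters $L_1+L_2=L-2$, with probability $\kappa w_{L_1}w_{L_2}/w_L\asymp w_{L_1\wedge L_2}$.

At any stopping time, the remaining components, called *holes*, are independent Boltzmann disks given their perimeters. For a hole, $|H|$ denotes its perimeter. To *freeze* a hole is to stop peeling it.

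**(F3)** The similarly normalised weight of *cylinders*, maps with two unweighted rooted faces of degrees $L,L'$, is proportional to $h(L)h(L')/(L+L')$ [CF]. In particular it is bounded. Peeling $\mathfrak M_\infty$ follows (F2) with $h$ replacing $w$ for the infinite hole [Cu].

**(F4)** We have $\mathbb E|M_L|\sim c_{\mathbf q}L^\alpha$. The variables $L^{-\alpha}e(M_L)$ have a bounded moment of some order greater than $1$, and $L^{-1/2}\operatorname{diam}_dM_L$ is tight in $(0,\infty)$. These facts follow from the coding of a pointed disk by $L/2$ independent labelled trees [BDG, LGM], together with the volume limit in [BC].

**(F5)** [LGM, CMR] We have $\mathbb P(|\mathfrak M|\ge n)\sim cn^{-1-1/\alpha}$. Put $\ell=(n/c_{\mathbf q})^{1/\alpha}$.

- $(\mathfrak M_n,d/\sqrt\ell,\mathrm{vol})$ converges to a randomly scaled stable gasket.
- $e(\mathfrak M_n)/|\mathfrak M_n|$ converges to a constant.
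- The largest face degree, divided by $\ell$, is tight in $(0,\infty)$.
- Choose one vertex on each face of degree at least $\varepsilon\ell$. The uniform measure on these vertices approximates $\mathrm{vol}$ as $n\to\infty$ and then $\varepsilon\to0$. Indeed, faces correspond to jumps of the coding stable excursion, and small jumps equidistribute in time.

Re-rooting gives, for any function $\phi\ge0$ of an unrooted map with a distinguished face,
$$\mathbb E\sum_{f:\deg f=L}\phi(\mathfrak M,f)=c\,\frac{g_Lw_L}{L}\,\mathbb E\big[e(M_L)\phi(M_L,\text{outer face})\big].\tag{1}$$
Regard the largest face of $\mathfrak M_n$ as its outer face. By (1) and (F5),
$$\mathbb P(\mathfrak M_n\in E,\ \Omega_A)\le C_A\sup_{\ell/A\le L\le A\ell}\mathbb P(M_L\in E).\tag{2}$$
Here $\Omega_A$ is the event that $e(\mathfrak M_n)\le An$ and the largest degree lies in $[\ell/A,A\ell]$. Its probability tends to $1$ as $A\to\infty$, uniformly in $n$.

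## 3. Strings

Let $\Delta$ be either $d$ or $R$. Both are metrics, increase under edge deletion, and add across bridges.

A *string* $\sigma$ is a disk with two marked corners and an extra edge attached at the second corner. Its ends are the first corner and the free end of this edge. Its boundary consists of two *arcs*, of lengths $p,q\ge1$. Put $|\sigma|=p+q$, let $\Delta(\sigma)$ be the distance between its ends, and let $\pi(\sigma)$ be $\kappa^{|\sigma|/2}$ times its Boltzmann weight.

The total weight of strings with arcs $(p,q)$ is $S(p,q)=\kappa w_{p+q-2}$. Put $S(0,0)=1$ for the empty string. Then
$$\sum_{p,q\le u}S(p,q)\asymp\sum_{p\le u,\ q\ge0}S(p,q)\asymp u^b.\tag{3}$$
Cutting at the bridges that separate its ends factors a string uniquely into irreducible strings, called *beads*. Weights multiply and $\Delta$ adds. Define
$$r_\Delta(u)=u^b\sum_{\text{beads }\beta:\ p_\beta,q_\beta\le u}\pi(\beta)\Delta(\beta),\qquad r=r_R.$$
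Let $X_{p,q}=1+\Delta(x,y)$, where the corners $x,y$ divide the boundary of $M_{p+q}$ into arcs of lengths $p,q$.

**Lemma 3.** For $p,q,u,t\ge1$ and every $k$,
$$\|X_{p,q}\|_k\le C_kr_\Delta(p\wedge q),\qquad \mathbb EX_{u,u}\ge cr_\Delta(u),\qquad t^br_\Delta(u)\le r_\Delta(tu)\le Ct\,r_\Delta(u).$$
In any disk, the $\Delta$-diameter of a boundary arc of length $u$ has $L^k$ norm at most $C_kr_\Delta(u)$.

*Proof.* The inequality $t^br_\Delta(u)\le r_\Delta(tu)$ is immediate. Distinguishing a bead gives
$$S(p+1,q+1)\,\mathbb EX_{p,q}=\sum_\beta\pi(\beta)\Delta(\beta)\,(S*S)(p+1-p_\beta,\,q+1-q_\beta).\tag{4}$$
Use (3), and the bound $S*S\ge cu^{2-2a}$ when both arguments are of order $u$. We obtain
$$\sum_{p,q<u}\mathbb EX_{p,q}\le Cu^2r_\Delta(u),\qquad \mathbb EX_{2u,2u}\ge cr_\Delta(u).\tag{5}$$

Now explore the hole containing $x$ and $y$. If its shorter arc has length $u$, peel the side at distance $i$ from $x$ on the longer arc, with $i$ uniform in $[u/4,u/2]$. The value $u$ never increases. Stop when a split separates $x$ from $y$, or when $u$ falls below a fixed constant, in which case $X$ is bounded.

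The peeled side is glued to the side at distance $j$ from $x$ on the shorter arc with probability $\asymp u^{-a}$, subject to parity. Given separation at this step, each value of $(i,j)$ therefore has probability at most $Cu^{-2}$. Moreover $X\le X'+X''$, where $X',X''$ are the conditionally independent variables of the two resulting disks. The first has arcs $(i,j)$. The second has an arc of length $u-1-j$.

Let $m_k=\sup\mathbb E(X_{p,q}/r_\Delta(p\wedge q))^k$ over $1\le p\wedge q\le u_*$. This is finite because $X_{p,q}\le1+p\wedge q$. By (5), $\mathbb EX'\le Cr_\Delta(u)$. Also $\mathbb E(1-j/u)^b\le1-c$. Hence $m_1\le C+(1-c)m_1$, so $m_1\le C$. Expanding the $k$th power gives
$$m_k\le(2^{-bk}+C/k)\,m_k+C_k\Big(1+\sum_{0<i<k}(1+m_i)(1+m_{k-i})\Big).$$
Interpolation between $m_1$ and $m_k$ bounds the last term by $C_k(1+m_k^{(k-2)/(k-1)})$. For large $k$ this bounds $m_k$ independently of $u_*$.

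The triangle inequality and (5) give the remaining two inequalities. Dyadic chaining bounds the norm of the diameter of an arc by $C_k\sum_i2^{i/k-bi}r_\Delta(u)$, which converges for $k>1/b$. ∎

A string *sits at* a boundary corner $x$ if its last edge is a bridge cutting it off from the rest of the map and $x$ is its first corner. In a cylinder or infinite map, the other boundary or the infinite part must lie in the rest. If the face at $x$ has degree $L\ge2|\sigma|$, then in all three settings
$$\mathbb P(\sigma\text{ sits at }x)\ge(1-|\sigma|/L)\,\pi(\sigma),\tag{6}$$
because $w_L$ and $h(L)/L$ are non-increasing. These events are disjoint for two strings neither of which is an initial segment of the other.

Letting $L\to\infty$ shows that beads have total weight at most $1$. Since $\sum S=\infty$, the total is exactly $1$. Let $\sigma_k$ be a concatenation of $k$ independent beads with law $\pi$.

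**Lemma 4.** We have
$$\mathbb P(|\sigma_k|>t)\le Ckt^{-b},\qquad \mathbb P\big(\sigma_k\text{ has an arc}\le v,\text{ or }\Delta(\sigma_k)<r_\Delta(v)\big)\le Cv^b/k.$$
Consequently, let $x$ be a corner of a boundary face of degree at least $u\ge v$. With probability at least $1-C(v/u)^{b/4}$, a string $\sigma\sigma'$ of length at most $\sqrt{uv}$ sits at $x$, where $\sigma$ contains all corners within $v$ of $x$ and $\Delta(\sigma')\ge r_\Delta(v)$ for both metrics.

*Proof.* Decomposing at the last partial sum below $t$ gives $\pi(|\beta|>t)\sum_{p+q\le t}S(p,q)\le1$. Hence $\pi(|\beta|>t)\le Ct^{-b}$, and the first bound follows by truncation. The bound on the arcs follows from (3) and Markov's inequality.

Apply (4) with $\Delta(\beta)^2$, using $\sum\Delta(\beta)^2\le X^2$. On beads with both arcs at most $v$, the variable $\Delta(\beta)/r_\Delta(v)$ then has first moment $v^{-b}$ and second moment at most $Cv^{-b}$. Thus $\mathbb E[1\wedge(\Delta(\beta)/r_\Delta(v))]\ge cv^{-b}$, and
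$$\mathbb P(\Delta(\sigma_k)<r_\Delta(v))\le e^{1-ckv^{-b}}.$$
For the last assertion, use (6) with two groups of $k=(u/v)^{b/4}v^b$ beads. ∎

In particular, taking $v=Ct(p\wedge q)$,
$$\mathbb P\big(X_{p,q}\le t\,r_\Delta(p\wedge q)\big)\le Ct^{b/4}.\tag{7}$$
From now on $X$ refers to resistance.

**Lemma 5.** As $u\to\infty$ and then $\delta\to0$, $\mathbb EX_{p,q}/\mathbb EX_{u,u}\to1$ uniformly over $p,q\in[(1-\delta)u,u]$.

*Proof.* Consider the bridges separating $x$ from $y$ whose sides are at least $(1-\sqrt\delta)u$ from $y$ along both arcs. Cut at the one nearest $y$. By Lemma 4, with probability tending to $1$ it exists and the string cut off at $x$ has both arcs longer than $\delta^{3/4}u$.

A given remainder has probability equal to its normalised weight times $S(p',q')/w_{p+q}$, where $p',q'$ are the arcs of that string. Replacing $(p,q)$ by $(u,u)$ changes this by a factor $1+o(1)$. The remainders can therefore be coupled to agree with probability tending to $1$. The removed strings have mean resistance at most $Cr(\sqrt\delta u)=o(r(u))$. Lemma 3 supplies uniform integrability. ∎

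A *piece* of a map is a string preceded by an edge, attached to the rest only by that edge and its own last edge.

Fix $\delta<1/10$ and an integer $m$. Call a string *$u$-rich* if it is a concatenation of three strings, each with the following property. However its two arcs are divided into cells of length $u$, with arbitrary offsets, it contains $m$ disjoint substrings such that

- each arc has length at least $(1-\delta)u$ and lies inside one cell;
- each substring has resistance at least $c_1r(u)$.

Put $U=\Lambda u$. A *$U$-gadget* is a bead with an inner face of degree in $[U,2U)$ that shares a $u$-rich piece with each of the bead's two arcs. Every simple path between the ends of a gadget traverses one of these two pieces.

**Lemma 6.** For $c_1$ small and $\Lambda$ large, depending on $\delta,m$, the $U$-gadgets of length at most $5U$ have weight at least $cU^{-b}$ for all large $U$.

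*Proof.* We first show that an infinite sequence of independent beads has a rich initial segment of length at most $U/100$ with probability at least $0.9$. It suffices to treat finitely many offsets, keeping the substrings $\delta u/10$ away from cell boundaries.

Consider the renewal process of pairs of arc lengths, and a square of side $\delta u/10$ in $[u/2,3u]^2$. The expected number of visits to the square is at least $c(\delta)u^b$. Given one visit, it is at most $Cu^b$. So the square is hit with probability at least $c(\delta)$.

Apply this to a square just after the start of a pair of cells, and then to one just before their end. By Lemma 4, the resistance requirement loses at most half of this probability if $c_1$ is small. Repeat these trials, ending each at the first renewal beyond length $10u$. Their lengths are tight on scale $u$, so the claim follows for large $\Lambda$.

Now take a disk with arcs $p,q\in[U,2U]$. Let $Q$ count pairs of edges $e,e'$, in the middle thirds of the respective arcs, that border a common inner face of degree in $[U,2U)$ and divide it into arcs longer than $U/4$. Deleting them leaves two disks. We also require rich strings of length at most $U/100$ to sit at the corner of $e$ in one disk and at that of $e'$ in the other. By (6),
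$$\mathbb EQ\ge c\,U^3\,U^{1-a}\,U^{-2a}/U^{-a}=cU^{2b}.$$

We have $Q\le Z^2$, where $Z$ counts boundary sides bordering inner faces of degree at least $U$. Peel four specified sides in turn. Given that the earlier ones count, the next counts with probability at most $C(U^{1-a}+t^{1-a})$, where $t$ is its distance to the earlier ones. The two terms correspond to a new face and to a face already revealed. Summing gives $\mathbb EZ^4\le CU^{4b}$.

Hence $\mathbb P(Q>0)\ge c$, and on this event the corresponding string contains a gadget. Summing over $p,q$ as in (4) gives $cU^b\le CU^{2b}\pi(\text{gadgets of length}\le5U)$. ∎

Gadgets have resistance at least $cr(U)$ and arcs longer than $u/2$. So the sum $u^{-b}r(u)$ grows by a factor $1+c$ between $U/(3\Lambda)$ and $5U$. Therefore
$$r(u)\ge cu^{b+c}.\tag{8}$$

## 4. The interior of a disk

By (F1) and (F2), peeling a hole of perimeter $L$ changes the expectation of $\sum_H1/w_{|H|}$ by
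$$-2\kappa\,w_L^{-1}\sum_{j\ge L}w_j\asymp-L.$$
Thus, for any exploration of $M_L$ and any stopping time,
$$\mathbb E\sum_H|H|^a\le CL^a,\qquad \mathbb E\sum_{\text{steps}}(\text{perimeter of the peeled hole})\le CL^a,\qquad \mathbb E\sum_H|H|^\alpha\le CL^\alpha.\tag{9}$$
The last bound follows by counting vertices.

The probability that any hole ever reaches perimeter $k$ is at most $C(L/k)^a$. The same bound holds for the expected number of inner faces of degree at least $k$, since a step in $H$ reveals one with probability at most $C|H|k^{-a}$.

**Lemma 7.** We have $r_d(u)\asymp\sqrt u$ and
$$\mathbb P\big(\operatorname{diam}_dM_L>\sqrt s\ \text{ or }\ \operatorname{diam}_RM_L>r(s)\big)\le C(L/s)^a.$$

*Proof.* Peel all the original boundary sides. Call the resulting holes generation $1$, and iterate.

During the first $cL^{a-1}$ steps, follow the larger hole. A step removes from it at most $2+j$ original sides, where $j$ is the smaller perimeter in a split, and $\mathbb E[j\wedge L]\le CL^b$. With probability at least $1/2$, all these steps therefore occur at perimeter at least $L/2$. The drift above then gives
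$$\mathbb E\sum_{H\in\text{generation }i}|H|^a\le Ce^{-ci}L^a.\tag{10}$$

Each hole shares a boundary vertex with its parent. So $\operatorname{diam}_\Delta M_L$ is at most twice the sum, over generations, of the largest boundary diameter. Outside probability $C(L/s)^a$, every hole of generation $i$ has $|H|\le se^{-c'i}$ and boundary diameter at most $r_\Delta(s)(|H|/s)^{b/2}$. This follows from (10) and Lemma 3 with $k\ge2a/b$. On this event $\operatorname{diam}_\Delta M_L\le Cr_\Delta(s)$.

Together with (7) and (F4), this gives $r_d(u)\asymp\sqrt u$. Changing $s$ by a constant factor finishes the proof. ∎

A *$u$-block* is a connected subgraph with at least $cu^\alpha$ vertices, $d$-diameter at most $C\sqrt u$, and $R$-diameter at most $Cr(u)$. By (F4) and Lemma 7, a disk of perimeter in $[u/4,u]$ is a $u$-block with probability bounded below.

**Lemma 8.** Mark $t$ boundary sides in independent disks of perimeter greater than $u$, where $u$ is large. Outside probability $Ce^{-ct/u}$, there are $ct/u$ disjoint $u$-blocks, each containing an endpoint of a marked side.

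*Proof.* Peel marked sides, freezing holes of perimeter at most $u$. Call a step successful if it creates a hole of perimeter in $[u/4,u]$. This has probability at least $cu^{1-a}$.

Each step peels or freezes at most $2u+2$ marked sides. The mean number lost on unsuccessful steps is at most $Cu^b=Cu\cdot u^{1-a}$. Hence, for small $\theta$,
$$\exp\big(\theta\cdot\#\text{lost sides}/u-\#\text{successes}\big)$$
is a supermartingale. Eventually all $t$ sides are lost. Finally, the holes created by successes are blocks independently with probability bounded below. ∎

**Lemma 9.** Let $T$ be large and $s\ge T^2$. Put
$$\mathcal V(y)=\{z:d(y,z)\le T\sqrt s,\ R(y,z)\le Tr(s)\}.$$
Outside probability $(L/s)^aO(T^{-\infty})$, every $y\in M_L$ satisfies one of the following: $|\mathcal V(y)|\ge(s/T^2)^\alpha$; or $L\le s$ and $\mathcal V(y)$ contains the boundary.

*Proof.* Fix $k$. By (10) and Lemmas 3 and 8, the following hold outside probability $C_k(L/s)^aT^{-k}$:

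- Every hole of generation $i$ has $|H|\le T^kse^{-c'i}$.
- Every hole with $|H|\le s$ has boundary $\Delta$-diameter at most $\sqrt T\,r_\Delta(s)(|H|/s)^{b/2}$.
- The boundary of each larger hole is covered by arcs of length $s$, each of $\Delta$-diameter at most $\sqrt T\,r_\Delta(s)$ and touching an $(s/T)$-block.

Follow the ancestry of $y$ back to the first hole of perimeter greater than $s$, or to $M_L$ if there is none. The distance travelled is at most $C_k\sqrt T\log T\;r_\Delta(s)$. The conclusion follows. ∎

## 5. Cutting a disk

A *$U$-wire* is a piece whose arcs have length at least $2U$ and one of whose beads is a $U$-gadget.

**Proposition 10.** There is $C_0=C_0(\alpha)$ with the following property. Let $A\ge2$, $L\le As$ and $U\le sA^{-C_0}$, with $U$ large. Outside probability $C(L/s)^\alpha/A$, the disk $M_L$ has a set $\mathcal C$ of at most $A^{C_0}$ edges such that:

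1. Each component of $M_L\setminus\mathcal C$ has $d$-diameter at most $\sqrt s/10$.
2. Each $e\in\mathcal C$ either cuts off a subgraph of diameter at most $\sqrt s/10$, or is an end edge of a $U$-wire of diameter at most $\sqrt s/10$.

If $L\le s/A^2$, one may take $\mathcal C=\varnothing$.

*Proof.* The last case is Lemma 7. Otherwise, replacing $A$ by $A^4$, it suffices to obtain failure probability $C/A$ for large $A$. We choose $s\gg s_1\gg s_2\gg s_3\gg U$ in this order, each ratio being a sufficiently large power of $A$. Exponents written $O(1)$ depend only on earlier choices.

*Step 1: exploration.* Peel uniformly chosen sides, freezing holes of perimeter at most $s_1$. Choose the next hole using only the history of perimeters. By (9), outside probability $C/A$ there are at most $T_0=A^{O(1)}s^{a-1}$ steps. The frozen holes satisfy
$$\mathbb E\sum(|H|/s)^a\le CA^\alpha(s_1/s)^{1/2}.$$
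By Lemmas 3 and 7, we may thus assume that each has diameter at most $\sqrt s/100$ and boundary diameter at most $A\sqrt s(|H|/s)^{1/4}$.

Call a split *big* if both perimeters are at least $s_2$. Otherwise call its smaller hole *dust*. The edges through which faces are revealed form a dual tree rooted at the outer face. Let $\mathcal C$ consist of the big split edges and the tree paths from their two faces to the outer face. A big split closes a dual cycle in $\mathcal C$. Hence $\mathcal C$ separates any two frozen holes that are not dust.

*Step 2: diameters.* From a dust hole, cross its split edge and follow the corner reached. Whenever that corner falls into new dust, repeat. This gives a path avoiding $\mathcal C$ to a frozen hole that is not dust.

Say that dust has type $k$, for dyadic $k$, if $1+|H|\in[k,2k)$. A step creates such dust with probability at most $Ck^{1-a}$. It puts a given corner in such dust with probability at most $Ck^b/s_1$. Fix $m_0\ge a/b$. The probability that some trajectory meets more than $m_0$ dust holes of one type is at most
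$$\sum_{k\le s_2}CT_0k^{1-a}\,(CT_0k^b/s_1)^{m_0}\le A^{O(1)}s_2/s.$$
Otherwise every trajectory, after leaving its first hole, has length at most $CA\sqrt s(s_2/s)^{1/4}$. Choosing $s_2$ proves (1).

*Step 3: the faces along $\mathcal C$.* Outside probability $C/A$:

- there are at most $AT_0s_2^{1-a}$ big splits;
- at most $AT_0s_3^{1-a}$ faces of degree at least $s_3$ are revealed;
- the other revealed faces have total degree at most $AT_0s_3^b$.

Colour a side black if its face, or a tree ancestor of its face, has degree less than $s_3$. Condition on all step types and perimeters. The positions remain independent and uniform.

The expected black fraction of a hole is preserved by a split, and by revealing a face of degree at least $s_3$. Revealing a face of degree $k<s_3$ increases it by at most $k/s_1$. Each side of a split edge is uniformly distributed. So the probability that a big split uses a black side is at most $A^{O(1)}(s_3/s)^b$.

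We may therefore assume that $|\mathcal C|\le A^{O(1)}$ and that all faces bordering $\mathcal C$ have degree at least $s_3$.

*Step 4: wires.* Call an edge *bad* if its faces have degree at least $s_3$ and it violates (2). By (F2) and (F3), the expected number of edges between two distinct such faces is at most
$$C(Ls_3^{1-a}+L^as_3^{2-2a}).$$
Under this counting measure, deleting the edge leaves a Boltzmann disk or cylinder.

A bridge cuts off a Boltzmann disk: the part away from the outer face, or the part of smaller perimeter if the bridge borders the outer face. The expected number of bridges for which this disk has perimeter $j$ is at most $Cw_j(L+L^a(1+j)^{1-a})$. By Lemma 7, those with $j<s_3$ contribute at most $CA^as_3^b$ bad edges in expectation.

There remain $A^{O(1)}s^b$ edges in expectation. At the corner left by such an edge, apply (6) to $(s_3/U)^{b/4}U^b$ beads. By Lemmas 4 and 6, outside probability $C(U/s_3)^{b/4}$ they form a $U$-wire of length at most $\sqrt{s_3U}$. This wire lies in the largest string at that corner with both arcs at most $\sqrt{s_3U}$. Given the rest, that string is Boltzmann, so Lemma 7 bounds its diameter. Thus
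$$\mathbb E\,\#\{\text{bad edges}\}\le CA^as_3^b+CA^{O(1)}s^b(U/s_3)^{b/4}.$$

Given the map and the past, a step peels a specified edge with probability at most $2/s_1$. Multiply the display by $2T_0/s_1$, and choose first $s_3$ and then $U$. Outside probability $C/A$, no bad edge is peeled. ∎

## 6. Volume at all scales

For $\mathfrak M_n$, put $\rho_j=2^{-j}\sqrt\ell$ and $r_j=r(\rho_j^2)$. Thus $r_{j+i}\le4^{-bi}r_j$.

Events $E_N$ hold *typically* if, for each $\eta>0$, there is $N_0$ such that for every $N_1$ and all sufficiently large $n$,
$$\mathbb P(E_N\text{ holds for all }N_0\le N\le N_1)\ge1-\eta.$$

**Lemma 11.** For every $\varepsilon>0$, typically, all vertices $x$ satisfy
$$|B(x,\rho_N)|\ge2^{-CN}n,\qquad \sum_{j=0}^N\frac{|B(x,\rho_j)|}{\rho_j^{2\alpha}}\le CN,\qquad \operatorname{diam}_RB(x,\rho_N)\le2^{\varepsilon N}r_N.$$

*Proof.* Apply Lemma 9 and (2) with $s=\rho_N^2$ and $T=2^{\varepsilon'N}$. Typically, every $\mathcal V(y)$ has at least $(s/T^2)^\alpha$ vertices. Using index $2N$ gives the first bound.

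For the second, use the mobile of the pointed Boltzmann map [BDG, LGM]. It is a two-type Galton–Watson tree. Its white vertices are the vertices other than the distinguished vertex $v_*$. Their labels equal $d(v_*,\cdot)$ up to a shift, and form an independent uniform bridge around each black vertex.

A white vertex has a black child of degree at least $i^2$ with probability at least $ci^{-2\alpha}$. So a white vertex with label $i\ge1$ has a grandchild with label at most $0$ with probability at least $ci^{-2\alpha}$. Fix the root label and visit white vertices in depth-first order, revealing their grandchildren. Then
$$\mathbf 1\{\text{all revealed labels are positive}\}\exp\Big(c\sum_{\text{visited }y}\operatorname{label}(y)^{-2\alpha}\Big)$$
is a supermartingale. Start it after $\rho_N^{2\alpha}$ visits. The tree survives that long with probability at most $C4^N/\ell$.

If the diameter is at most $2^N\sqrt\ell$, one of $C4^N$ deterministic root labels puts the minimum label in $[1,\rho_N]$. The omitted vertices contribute $O(1)$ to
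$$F(v_*):=\sum_y(\rho_N+d(v_*,y))^{-2\alpha}.$$
The pointed probability of this diameter bound together with $F(v_*)>C_1N$ is therefore at most $C16^N\ell^{-1}e^{-cC_1N}$.

The sum in the lemma is at most $CF(v)$ for every $v\in B(x,\rho_N)$, and there are at least $2^{-CN}n$ such $v$. Remove the pointing and divide by $\mathbb P(|\mathfrak M|\ge n)\asymp1/(n\ell)$. The resulting error $2^{CN}e^{-cC_1N}$ is summable for large $C_1$.

Finally, vertices of $B(x,\rho_N)$ at mutual resistance greater than $2Tr_N$ have disjoint sets $\mathcal V$, all inside $B(x,2T\rho_N)$. There are at most $CNT^{4\alpha}$ of them. Since the ball is connected, its $R$-diameter is at most $CNT^{4\alpha+1}r_N$. Take $\varepsilon'$ small. ∎

## 7. Good balls around every point

A *$U$-barrier* between two sets is a family of $(U/\Lambda)$-rich pieces such that every simple path between the sets traverses one of them. Each piece must lie between a face of degree in $[U,2U)$ and a face of degree at least $2U$.

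We first work in the unconditioned map $\mathfrak M$. Write $B_t=B(o,t)$. Let $\mathcal F_t$ describe the exploration that peels every edge with an endpoint at distance less than $t$ from $o$. Corners of the remaining holes where an edge was deleted are *active*. Their vertices are exactly those at distance $t$.

Put $v(\rho)=1+\rho^{-2\alpha}|B_{16\rho}|$. Let $\Theta(\rho)\ge1$ be the least number such that

- **(a)** $R(B_{4\rho},B_{8\rho}^c)\ge r(\rho^2)/\Theta$;
- **(b)** each vertex of $B_{2\rho}$ is within resistance $\Theta r(\rho^2)$ of some vertex of $B_\rho$, with resistance measured inside $B_{9\rho}$.

For $y,z\in B_{4\rho}$ we will use
$$R(y,z)\le\tfrac12R(B_{4\rho},B_{8\rho}^c)\quad\Longrightarrow\quad R_{B_{9\rho}}(y,z)\le2R(y,z).\tag{11}$$
To see this, test $1/R(y,z)$ with the minimum of two equilibrium potentials: the one from $y$ to $z$ in $B_{9\rho}$, and the one from $B_{4\rho}$ to $B_{8\rho}^c$.

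**Lemma 12.** For fixed large $T$ and sufficiently large $\rho$,
$$\mathbb P\big(\Theta(\rho)>T^C,\ v(\rho)\le T\mid\mathcal F_{\rho/2}\big)=O(T^{-\infty}).$$
Moreover, given $\eta>0$, for large $T$ there is $K$ such that the following holds for every sufficiently small $\vartheta$ and all large $\rho$. With conditional probability at least $1-\eta$, either $v(\rho)>T$, or $B_{2\rho}$ contains a $\vartheta\rho^2$-barrier between $B_\rho$ and $B_{2\rho}^c$ with at most $K$ pieces.

*Proof. Step 1: the active boundary.* Put $s_0=\rho^2/T^2$ and let $t\in[\rho,8\rho]$. Choose a maximal family of active corners at mutual boundary distance at least $s_0$ in the holes of perimeter greater than $s_0$. Let $G_t\in\mathcal F_t$ be the event that this family has at most $T^5$ members and
$$\sum_{|H|\le s_0}(|H|/s_0)^\alpha\le T^5.$$

If the first condition fails, apply Lemma 8 to arcs of length $s_0$ at $T^5$ of the corners. By Lemma 3 these arcs have diameter at most $\rho$, outside probability $O(T^{-\infty})$. If the second fails, use that each small hole is independently an $|H|$-block with probability bounded below.

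In either case $|B_{16\rho}|\ge cT^5s_0^\alpha>T\rho^{2\alpha}$, outside probability $O(T^{-\infty})$. Hence
$$\mathbb P(G_t^c,\ v(\rho)\le T\mid\mathcal F_t)=O(T^{-\infty}).$$

*Step 2: localisation.* Work on $G_t$. Given $s\ge s_0$ and $A$, form a family of disks as follows. Take every hole of perimeter at most $As$. At each chosen corner of a larger hole, take the largest string with both arcs at most $As/2$.

Each disk is Boltzmann given its perimeter $L_i$, and has an active boundary vertex. Also $\sum(L_i/s)^\alpha\le CT^5A^\alpha$. Apply Lemma 4 with $v=Cs$. Outside probability $CT^5A^{-b/4}$, the ball of radius $\sqrt s$ around each active vertex, taken in its hole, lies in one of these disks.

*Step 3: barriers.* Take $s=s_0$ and apply Proposition 10 to each disk, with $A^3$ in place of $A$. A simple path from $B_t$ to $B_{t+\sqrt s}^c$ has a subpath of diameter at least $\sqrt s/5$ in the middle third of this band. Choose it to start at distance $t+\sqrt s/3$ from $o$ and to stay within $\sqrt s/4$ of its start.

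This subpath and its $\sqrt s/10$-neighbourhood lie in one of the disks and contain no active vertex. So the subpath uses an edge of that disk's set $\mathcal C$. A simple path cannot enter and leave a subgraph cut off by one edge. It must therefore traverse a wire, and hence a rich piece of its gadget. Since the wire has no active vertex, its arcs lie on faces of $\mathfrak M$.

Thus, for $U\le s_0A^{-3C_0}$, the band contains a $U$-barrier with at most $CT^5A^C$ pieces, outside probability $CT^5A^{-b/4}$. This proves the second assertion.

*Step 4: condition (a).* Take $A$ to be a fixed power of $T$ that makes the last failure probability at most $1/2$, and take $U=s_0A^{-3C_0}$. In a barrier with $k$ pieces, some piece carries current at least $1/k$. So a barrier gives resistance at least $T^{-C}r(\rho^2)$ across its band. Examine $T$ successive disjoint bands between radii $4\rho$ and $8\rho$. The probability that every $G_t$ holds and every band fails is at most $2^{-T}$.

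*Step 5: condition (b).* Use Step 2 with $t=\rho$, $s=4\rho^2$ and $A$ an arbitrarily large power of $T$. Apply Lemma 9 in each disk at scale $s'=\rho^2T^{-C'}$. Outside probability $O(T^{-\infty})$, each $y\in B_{2\rho}$ is either within resistance $Tr(s')$ of a vertex of $B_\rho$, or has $|\mathcal V(y)|\ge(s'/T^2)^\alpha$.

On $\{v(\rho)\le T\}$, apply the packing argument of Lemma 11 along a geodesic to $o$. It joins $y$ to $B_\rho$ by at most $T^C$ steps of resistance at most $CTr(s')$. For a sufficiently large fixed $C'$, Step 4 and (11) localise each step to $B_{9\rho}$. ∎

Put $U_j=\vartheta\rho_j^2$ and $u_j=U_j/\Lambda$. Write $tB$ for the concentric dilation of a ball $B$. Call $B=B(x,\rho_j)$ *good* if

- **(G1)** any two vertices of $4B$ have resistance at most $Kr_j$ inside $40B$;
- **(G2)** $3B$ contains a $U_j$-barrier between $\frac12B$ and $(3B)^c$ with at most $K$ pieces.

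**Proposition 13.** Fix $\delta,m,\Lambda$. For sufficiently small $\vartheta$ there is $K$ such that, typically, every $x\in\mathfrak M_n$ has $B(x,\rho_j)$ good for at least $0.9N$ indices $j\in[N,2N]$. Also, for every $\varepsilon>0$, typically,
$$d(x,y)\ge16\rho_N\quad\Longrightarrow\quad R(x,y)\ge2^{-\varepsilon N}r_N.\tag{12}$$

*Proof.* Fix a small $\eta$. For $N-2\le j\le3N$, write $v_j=v(\rho_j)$ and $\Theta_j=\Theta(\rho_j)$. Define
$$\xi_j=\mathbf 1_{\{v_j\le N^2\}}\min\Big(N,\log^+\frac{\Theta_j}{(Tv_j)^C}\Big)+\mathbf 1\{v_j\le T\text{ and the barrier of Lemma 12 is absent}\}.$$
Apply Lemma 12 and sum over dyadic values of $v_j$. For any $p$, we can choose $T$, and then the barrier parameters, so that
$$\mathbb E[e^{p\xi_j}\mid\mathcal F_{\rho_j/2}]\le2$$
for large $n$. Since $\xi_j$ is $\mathcal F_{17\rho_j}$-measurable, Hölder's inequality over residue classes modulo $6$ gives
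$$\mathbb P\Big(\sum\xi_j>\eta N\ \Big|\ \mathcal F_{\rho_{3N}/2}\Big)\le2^Ne^{-p\eta N/6}.$$

The event $|B_{\rho_{3N}/4}|\ge2^{-CN}n$ is measurable for this conditioning. By (F5), its probability is at most $2^{C'N}\mathbb P(|\mathfrak M|\ge n)$. Moreover, the root edge is uniform, and on $\Omega_A$ every ball of radius $\rho_{3N}$ typically carries a fraction at least $2^{-C'N}$ of the possible roots. Choose $p$ large enough to absorb both factors. Then, typically, every $x$ is within $\rho_{3N}$ of a vertex $o'$ from which $\sum\xi_j\le\eta N$.

Work from $o'$. By Lemma 11, $\sum v_j\le CN$. For large $T$, the barrier is therefore absent at no more than $2\eta N$ indices, and
$$\sum_j\log^+(\Theta_j/T^{2C})\le2\eta N.$$
As $\eta$ is arbitrary, this proves (12). It also shows that all but $C\eta N$ indices $j\in[N,2N]$ satisfy
$$\Theta_i\le2T^{2C}\,2^{b(i-j+2)}\qquad(j-2\le i\le3N).$$
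Indeed, each $i$ excludes at most $C\log^+(\Theta_i/T^{2C})$ values of $j$.

For such $j$, iterating (b) joins each vertex of $B(o',8\rho_j)$ to $B(o',\rho_{3N})$, inside $B(o',36\rho_j)$, with resistance at most $\sum_i\Theta_ir_i\le CT^{2C}r_j$. The innermost ball has $R$-diameter $o(r_j)$ by Lemma 11, and (11) localises this bound. This gives (G1). The barrier around $o'$ gives (G2). ∎

## 8. Reduction to a finite network

Give each face an independent uniform corner, its *origin*. Fix $\varepsilon>0$. Faces of degree at least $\varepsilon\ell$ are *large*, and their origins are the *marked vertices*. We assume there is at least one. Let $\delta'$ be an independent uniform variable in $[2\delta,3\delta]$.

The edges shared by two distinct faces form a *class*. Removing them splits the map into a cycle of components, the beads of the class. Any other class borders an inner face of one of these beads, and so lies within that bead.

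Let $J$ be a finite set of indices. For $j\in J$, consider each class between a face of degree in $[U_j,2U_j)$ and a face of degree at least $2U_j$. Place division corners every $u_j$ sides along both faces, starting at their origins.

- A bead is *blocked* if one of its arcs contains a division corner or one of its inner faces is large.
- A *run* is a maximal sequence of consecutive unblocked beads, together with the class edges between them and at both ends.
- A run is *full* if its underlying disk has both arcs of length at least $(1-\delta')u_j$.
- The beads containing marked vertices divide the cycle into intervals. The full runs in one interval form a *comb*, and they are *selected* if there are at least $m$ of them.

A comb has at most $2\Lambda+1$ runs. For any flow between marked vertices, they all carry the same current.

Runs avoid the marked vertices, so any two runs are nested or disjoint. If a run lies inside another, so does its whole comb. Contract every edge outside the maximal selected runs, and let $R^J\le R$ be the resulting resistance.

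Replace each maximal selected run by one edge labelled with its index $j$. This gives a finite graph $\mathcal N(J)$ with marked vertices. Let $\widehat R^J$ be its resistance when edges labelled $j$ have the deterministic resistance
$$\mu_j=\mathbb EX_{u_j,u_j}.$$

**Proposition 14.** Fix $\varepsilon,\omega>0$. If $\delta$ is small and $m$ is large, the following holds whenever $\min J$ and then $n$ are large. With probability at least $1-\omega$,
$$|R^J-\widehat R^J|\le\omega R^J\quad\text{on all marked pairs.}$$

*Proof.* By (2), we may work in a disk. Condition on everything outside the maximal selected runs, including their arc lengths. Replace one of them by any disk with the same arcs and no large inner face. This does not alter which runs are maximal and selected. So these runs are independent Boltzmann disks, conditioned to have no large inner face. Within one comb, this conditioning has probability tending to $1$ as $\min J\to\infty$.

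Let $Z$ be the total resistance of a comb of $k\ge m$ runs of index $j$. By Lemmas 3 and 5, $Z/(k\mu_j)$ is close to $1$ in $L^2$. By (7),
$$\mathbb P(Z\le tk\mu_j)\le C2^k(Ct^{b/4})^{k/2},$$
so the reciprocal is uniformly integrable for large $m$. Thus, for any prescribed $\omega'>0$,
$$\mathbb EZ\le(1+\omega')k\mu_j,\qquad \mathbb EZ^{-1}\le(1+\omega')/(k\mu_j).$$

Treat each comb as one resistor. Effective resistance is concave in the resistances, and effective conductance is concave in the conductances. Hence, conditionally,
$$\mathbb E\big[R^J/\widehat R^J+\widehat R^J/R^J-2\big]\le2\omega'$$
for each marked pair, unless both quantities vanish. The number of marked vertices is tight, so the result follows. ∎

The next proposition is the central step. Any half of the scales suffices to carry almost all the resistance.

**Proposition 15.** Fix $\varepsilon,\delta,m,\Lambda,\vartheta$ as above, and $\omega>0$. There is $k$ with the following property. Let $N_1<\dots<N_k$, each sufficiently large in terms of its predecessors. Let $J=\bigcup J_i$, where $J_i\subset[N_i,2N_i]$ and $|J_i|\ge N_i/2$. For large $n$, with probability at least $1-\omega$,
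$$R-R^J\le\omega\,r(\ell)\quad\text{on all marked pairs.}$$

*Proof.* Measure resistance in units of $r(\ell)$. Outside an event of small probability, the $R$-diameter and $|\mathfrak M_n|/n$ are bounded, and Lemma 11 and Proposition 13 apply at all scales used below.

Fix a marked pair, with unit-current potential $\varphi$. Let $\mathsf e$ be its energy measure on edges. We also regard it as a measure on vertices, giving half of each edge's energy to each endpoint. For small $\eta$, put $\mathsf m=\mathsf e+\eta|\cdot|/n$.

Let $E_i$ be the set of edges outside all selected runs with index in $J_1\cup\dots\cup J_i$, with $E_0$ the set of all edges. Let $Z_i$ consist of the marked vertices and the ends of the selected runs from blocks before $i$. Let $A_i$ be the set of vertices incident to $E_{i-1}$ at distance at least $\rho_{N_i/2}$ from $Z_i$.

The size of $Z_i$ is tight and does not depend on $N_i$. By Lemma 11, if $N_i$ is large we may assume
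$$|Z_i|\cdot\max_x\operatorname{diam}_RB(x,2\rho_{N_i/2})\le\eta.\tag{13}$$
The energy of a unit current in a set is at most the oscillation of its potential there, which is at most the set's $R$-diameter. So the neighbourhoods of $Z_i$ excluded from $A_i$ carry energy at most $\eta$.

*Choosing balls.* We have $\mathsf m(B(x,\rho_{2N_i+3}))\ge\eta2^{-CN_i}$, and the total mass is bounded. Telescoping logarithms shows that, for all but $N_i/10$ indices $j\in[N_i,2N_i]$, the ball $B=B(x,\rho_j)$ satisfies
$$\mathsf m(64B)\le C\,\mathsf m(\tfrac18B).\tag{14}$$
Here $C$ is independent of $\eta$ once $N_i$ is large. Hence each $x\in A_i$ has a good ball satisfying (14) with index $j\in J_i$.

The ball $64B$ contains no marked vertex, and all its edges belong to $E_{i-1}$. In each piece of its barrier, one of the three parts in the definition of richness avoids both face origins. That part gives $m$ full runs in one comb. Thus each barrier piece contains a substring of resistance at least $cr_j$ that lies in a selected run of index $j$.

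*Energy decay.* The random current path can visit $\frac12B$ only by traversing one of these at most $K$ substrings. Let $\mathsf e'$ be the restriction of $\mathsf e$ to $E_{i-1}\setminus E_i$. The probability of a visit is then at most $C(\mathsf e'(3B)/r_j)^{1/2}$. By (G1),
$$\operatorname{osc}_{4B}\varphi\le C\big(r_j\,\mathsf e(40B)\big)^{1/2}.\tag{15}$$
The potential decreases along the path, so $\mathsf e(\frac18B)$ is at most the visit probability times this oscillation. Therefore
$$\mathsf e(\tfrac18B)^2\le C\,\mathsf e'(3B)\,\mathsf m(40B).$$
Combine this with (14), considering which of the two terms of $\mathsf m(\frac18B)$ is larger. We obtain
$$\mathsf m(64B)\le C\,\mathsf e'(3B)+C\eta|\tfrac18B|/n.$$
By Vitali's lemma, choose balls with the $3B$ disjoint and the $10B$ covering $A_i$. Summing gives
$$\mathsf e(E_{i-1})\le C\,\mathsf e(E_{i-1}\setminus E_i)+C\eta.$$
Consequently
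$$\mathsf e(E_{k-1})\le C(1-c)^k+C\eta.\tag{16}$$

*Contracting the remaining edges.* At stage $k$, choose balls with the $\frac18B$ disjoint and the $\frac25B$ covering $A_k$. Each has a function $\psi_B$ with values in $[0,1]$ such that:

- $\psi_B=1$ on $\frac12B$ and $\psi_B=0$ outside $3B$;
- $\psi_B$ varies only along the chosen substrings;
- its energy is at most $C/r_j$.

To construct it, give each substring edge a length equal to its potential drop under unit voltage across that substring, taking the maximum where substrings overlap. Give other edges length zero. Then take $\psi_B=(1-\text{distance to }\frac12B)^+$.

On $4B$ put $f_B=\min_{4B}\varphi+\psi_B\operatorname{osc}_{4B}\varphi$, and put $f_B=-\infty$ elsewhere. Let $f=\max(\varphi,\max_Bf_B)$.

Wherever $\psi_B=0$, we have $f_B\le\varphi$. So the energy of $f$ exceeds that of $\varphi$ by at most $C\sum_B(\operatorname{osc}_{4B}\varphi)^2/r_j$. By (14) and (15), this is at most $C(\mathsf e(E_{k-1})+\eta)$.

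Let $yz\in E_k$ be incident to $A_k$. Both endpoints lie in some $\frac12B$, where $f_B\ge\max(\varphi(y),\varphi(z))$. Any $f_{B'}$ exceeding $\varphi$ at one endpoint takes the same value at the other. Hence $f(y)=f(z)$.

The remaining edges of $E_k$ lie near $Z_k$. By (13), their $f$-values lie in intervals of total length at most $C\eta$. Compose $f$ with the $1$-Lipschitz map that collapses these intervals. The result is constant across every edge of $E_k$, and its difference between the two marked vertices is at least $R-C\eta$. The Dirichlet principle gives
$$R^J\ge2(R-C\eta)-\big(R+C\,\mathsf e(E_{k-1})+C\eta\big).$$
Conclude from (16), choosing $k$ large and $\eta$ small. ∎

## 9. Universality of the finite network

Peel $M_L$ in continuous time. Each side has an independent exponential clock of rate $\ell^{-b}$, started when its face is revealed. The *size* of a step is the degree of the new face, or the smaller perimeter in a split.

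The *$\tau$-skeleton* consists of the edges peeled in steps of size at least $\tau\ell$, together with the tree paths from their faces to the outer face. We record its dual, which is a connected plane graph. We also record the degrees of the faces involved and the positions of the skeleton's sides along them.

Primes refer to a second weight sequence with the same $\alpha$.

**Lemma 16.** Suppose $\ell,\ell'\to\infty$, and $L/\ell$ and $L'/\ell'$ have the same limit in $(0,\infty)$. The two disks can be coupled so that, with probability tending to $1$, their $\tau$-skeletons have the same plane graph, and their rescaled degrees, positions and volumes differ by $o(1)$.

*Proof.* Freeze holes at perimeter $\sigma\ell$. By (9), the probability that a frozen hole would later produce a step of size at least $\tau\ell$ is $O(\sigma^{1/2}\tau^{-a})$. By (F4) and (9), as $\sigma\to0$ the total volume differs from the sum of the mean volumes of the frozen holes by $o(\ell^\alpha)$ in probability. It therefore suffices to treat a fixed generic $\sigma$.

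In probability, there are $O(\ell^{a-1})$ steps, all perimeters are $O(\ell)$, and steps of size at most $\eta\ell$ have total size $O(\eta^b\ell)$. By (F1) and (F2), the rescaled rates of larger steps converge. At perimeter $x$, the limiting rates are proportional to
$$x\Big(\frac{x}{y(x+y)}\Big)^a dy\quad\text{for faces},\qquad x\Big(\frac{x}{y(x-y)}\Big)^a dy\quad\text{for splits}.$$
The ratio of the two constants depends only on $\alpha$.

Standard convergence of Markov jump processes now shows that, up to a constant time change, the two trees of perimeters have the same limit; compare [BBCK]. This limit has finitely many unfrozen branches and summable jumps. We can therefore couple the trees and match their steps so that the relative step sizes $z,z'$ satisfy $\sum|z-z'|\to0$. An unmatched step is paired with size zero. The volumes then agree asymptotically, since $\alpha>1$.

Given the trees, the steps occur at independent uniform positions. Following an idea of Kammerer [K], trace the finitely many sides peeled in steps of size at least $\tau\ell$ backwards in time.

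- Reversing a split inserts the smaller boundary into the larger at a uniform point.
- Reversing a face step collapses a uniform arc to one side. A traced side in that arc belongs to that face. Record its position and continue with the side to which the arc collapses.

This procedure reconstructs the skeleton.

Parametrise each boundary by $\mathbb R/\mathbb Z$, and use the same uniform positions for matched steps. Centred at that position, a collapse or insertion is a monotone circle map with mean displacement zero. Applying the same map to two points therefore preserves the expected distance between their lifts. Changing the size from $z$ to $z'$ adds $O(|z-z'|)$. Only finitely many steps insert a boundary that carries traced sides, and each multiplies the expected error by a bounded factor. Lattice rounding contributes $O(\ell^{a-2}+\ell'^{a-2})$ in total.

So the expected distance $\epsilon$ between corresponding traced sides tends to zero, uniformly over steps. The probability that a collapsed arc ever captures one but not the other is at most
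$$C\sum\big(\epsilon\wedge z+|z-z'|\big)\to0.$$
The maps preserve cyclic order. Each newly added side is placed differently in the two cyclic orders with probability $O(\epsilon)$. The skeletons therefore agree as claimed. ∎

**Proposition 17.** Fix the parameters of Section 8 and finitely many sets $J$, with $\min J$ large. As $n,n'\to\infty$, the maps $\mathfrak M_n,\mathfrak M'_{n'}$ can be coupled so that, with probability tending to $1$, $\mathcal N(J)=\mathcal N'(J)$ for each $J$ and $|\mathfrak M_n|/n-|\mathfrak M'_{n'}|/n'=o(1)$.

*Proof.* We first show that, in a disk, the skeleton determines the network with high probability when $\tau$ is small. Call a face *relevant* if its degree is at least $\min_{j\in J}U_j$. The number of relevant faces has bounded mean. They all belong to the skeleton for small $\tau$. By the freezing argument above, they are all revealed by a tight time.

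The expected number of runs with both arcs at least $u_j/2$ is bounded, by planarity. Given its exterior, each such run is Boltzmann conditioned on an event of probability at least $1/2$. Fix a small $\eta$. By Lemma 4, with high probability each of these runs has $c\ell^b$ class edges within boundary distance $\eta\ell$ of each end, for $c$ small. By Section 4, these end portions contain no relevant inner face with high probability. Given the map, the clocks are independent. So, for $t$ large, an edge near each end is peeled by time $t$ with high probability.

We must check that these edges are peeled in steps of size at least $\tau\ell$. Around each hole, list the relevant faces to which its sides belong, ignoring other sides. Call a change of face in this cyclic list a *junction*.

Revealing a relevant face adds at most two junctions. A split adds at most two, and only if its smaller part, including the two glued sides, contains a junction. While perimeters are $O(\ell)$, this happens at bounded rate per junction, since
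$$\ell^{-b}\sum_{j\le C\ell}(j+2)w_j=O(1).$$
So the number of junctions is tight up to time $t$. A split of size less than $\tau\ell$ between distinct relevant faces must enclose a junction. It occurs at rate $O(\tau^b)$ per junction, so none occurs by time $t$ with high probability when $\tau$ is small.

Two skeleton edges of a class lie in the same run exactly when one of the regions between them has no division corner and no large inner face. The skeleton and origins determine this. They also determine the combs and the nesting of runs, and the arc lengths of the above runs to within $2\eta\ell$. Since $\delta'$ has a density, they identify the full runs with high probability as $\eta\to0$. Finally, $\mathcal N(J)$ is obtained by contracting all edges except one skeleton edge in each maximal selected run. By planar duality, the skeleton determines this contraction.

Apply Lemma 16, using the same $\delta'$ and the same relative origins in both disks. Origins are uniform, and limiting inner face degrees have densities. So the probability that a position or degree is within $o(\ell)$ of a threshold tends to zero. This proves the assertion for disks, for almost every limiting perimeter.

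For spheres, apply (1) to the largest face. The rescaled weights $g_Lw_L/L$ converge to a multiple of $x^{-2a-1}dx$ for both models. By (F5), the remaining density is asymptotically proportional to
$$\frac{|M_L|}{n}\,\mathbf 1\{|M_L|\ge n,\ \text{the outer face is largest}\}.$$
These densities agree asymptotically in the coupling. Indeed, ties between degrees are negligible, and so is $|M_L|/n\approx1$, by (F5). Truncating on $\Omega_A$ completes the proof. ∎

## 10. Proof of Theorem 1

**Tightness.** By Lemma 11, $R/r(\ell)$ is asymptotically equicontinuous for $d/\sqrt\ell$. By (F5) and the Arzelà–Ascoli theorem, every sequence has a subsequence along which it converges to a continuous pseudometric on the stable gasket. By (12), the limit is a metric.

It is also a resistance metric. On a finite set, the conductance joining $x$ and $y$ in the reduced network is at most $1/R(x,y)$. These conductances therefore have subsequential limits, which realise the limiting metric. In addition, $\operatorname{diam}_R\mathfrak M_n/r(\ell)$ is tight in $(0,\infty)$.

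**Uniqueness up to a constant.** Take two convergent subsequences, possibly with different weights, and include $|\mathfrak M_n|/n$ in the data. Write $\bar R=R/r(\ell)$ and $\bar R'=R'/r'(\ell')$.

Fix $\omega>0$. By (F5) and equicontinuity, choose $\varepsilon$ so that the marked vertices approximate both spaces within $\omega$ in the GHP metric, with probability at least $1-\omega$. Choose common parameters for Propositions 14 and 15. Choose $2k$ blocks $[N_i,2N_i]$ growing so rapidly that Proposition 15 applies to any $k$ of them.

Consider the deterministic ratios
$$\lambda_j=\frac{\mu_j/r(\ell)}{\mu'_j/r'(\ell')}.$$
Take their median in each block, and let $\lambda$ be a median of these $2k$ numbers. There are then two sets $J^+,J^-$, both admissible in Proposition 15, with $\lambda_j\ge\lambda$ on $J^+$ and $\lambda_j\le\lambda$ on $J^-$.

Couple the networks by Proposition 17. Rayleigh monotonicity gives
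$$\frac{\widehat R^{J^+}}{r(\ell)}\ge\lambda\,\frac{\widehat R'^{J^+}}{r'(\ell')},\qquad \frac{\widehat R^{J^-}}{r(\ell)}\le\lambda\,\frac{\widehat R'^{J^-}}{r'(\ell')}.$$
By Propositions 14 and 15, both networks approximate the true resistance. So, with probability at least $1-C\omega$,
$$|\bar R-\lambda\bar R'|\le C\omega\,(1+\bar R+\lambda+\lambda\bar R')\quad\text{on all marked pairs.}$$
Both diameters are tight in $(0,\infty)$, so $\lambda$ stays in a compact subset of $(0,\infty)$ as $\omega\to0$. Passing to a limit, the two subsequential limits have the same law up to a deterministic factor in the metric.

**Normalisation.** Define $\gamma_n$ by
$$\mathbb E\exp(-\operatorname{diam}_R\mathfrak M_n/\gamma_n)=\tfrac12.$$
Then $\gamma_n\asymp r(\ell)$, and this normalisation fixes the factor. This proves (1), jointly with $|\mathfrak M_n|/n$.

For $t\ge1$, the map $\mathfrak M_{tn}$ is $\mathfrak M_n$ conditioned on $|\mathfrak M_n|/n\ge t$. This is a continuity event of positive limiting probability. Hence $\gamma_{tn}/\gamma_n$ converges to a positive limit depending only on $t$ and $\alpha$. So $\gamma_n$ is regularly varying, with an index that we call $\zeta/(2\alpha)$.

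It follows that $r(u)=u^{\zeta/2+o(1)}$. Now (8) gives $\zeta>2b=3-2\alpha$, and $R\le d$ gives $\zeta\le1$. Every limit point of $r_N/r_0$ as $n\to\infty$ is comparable to $2^{-\zeta N}$. Lemma 11 and (12) therefore give (3).

**The walk.** Croydon's theorem [Cr, Theorem 1.2] states that pointed GHP convergence of compact resistance metric spaces, with measures of full support, implies convergence of the associated processes in a common isometric embedding. The root has law $\mathrm{vol}$, so our convergence holds in the pointed sense.

The process associated with $(\mathfrak M_n,R/\gamma_n,\mathrm{vol})$ is simple random walk with jump rate $2e(\mathfrak M_n)\gamma_n$. The law of large numbers for its holding times gives (2). The jump sizes tend to zero, so the limit has continuous paths. ∎

## 11. Proof of Theorem 2

**Finding a large pocket.** Peel the infinite hole of $\mathfrak M_\infty$, and let $L_t$ be its perimeter. By (F1) and (F3), a step from perimeter $L$ to $L'$ satisfies, for $A\ge2$,
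$$\mathbb E|\log(L'/L)|\le CL^{1-a},\qquad \mathbb P(L'\ge AL)\asymp A^{1-\alpha}L^{1-a}.\tag{17}$$

Fix $\varepsilon>0$ and a large $\ell$, and put $A=\log\ell$. Let $\tau$ be the first time that $L_t\ge\ell$. Let $\tau'$ be the first later time at which the perimeter is multiplied by at least $A$. By (17), both are finite, and
$$\mathbb P(L_\tau>\ell^{1+\varepsilon})\le C\ell^{-\varepsilon(\alpha-1)},\qquad \mathbb E\sum_{\tau<t\le\tau'}|\log(L_t/L_{t-1})|\le CA^{\alpha-1}.$$
Outside probability $C_\varepsilon(\log\ell)^{-1/2}$, we thus have $L_{\tau'-1}\ge\ell^{1-\varepsilon}$ and $L_{\tau'}\le\ell^{1+2\varepsilon}$.

At time $\tau'$, apply Lemma 4 at a corner of the old boundary, with $v=L_{\tau'-1}$. It fails with probability at most $CA^{-b/4}$. Otherwise the arcs of $\sigma'$ lie on the new face, so its last edge is a bridge of $\mathfrak M_\infty$ separating the root from infinity.

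Call the finite side of such a bridge a *pocket*. Let $P$ be the outermost pocket of perimeter at most $\ell^{1+2\varepsilon}$. There are finitely many candidates: by (F3), the expected number with perimeter $j$ is at most
$$Cw_j\,\mathbb Ee(M_j)\sum_ig_{i+j+2}h(i)<\infty.$$
The construction above shows that
$$B(o,c\ell^{(1-\varepsilon)/2})\subset P,\qquad R(o,P^c)\ge r(\ell^{1-\varepsilon}).$$

Given its exterior and its perimeter $j$, the pocket $P$ is $M_j$ biased by its number of edges, which counts the choices of root. Apply (F4), Hölder's inequality and Lemma 7. Outside probability $\ell^{-c}$,
$$\operatorname{diam}_dP\le\ell^\varepsilon\sqrt j,\qquad \operatorname{diam}_RP\le r(\ell^{2\varepsilon}j),\qquad \ell^{-\varepsilon}\le e(P)/j^\alpha\le\ell^\varepsilon.$$
In particular $j\ge c\ell^{1-3\varepsilon}$.

All failure probabilities are summable along $\ell_k=\exp(k^{8/b})$, and $\log\ell_{k+1}/\log\ell_k\to1$. By Borel–Cantelli and a diagonal choice of $\varepsilon$, there are almost surely finite sets $P_k$ such that:

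- $P_k$ lies between two balls about $o$ of radius $\ell_k^{1/2+o(1)}$;
- its total degree is $V_k=\ell_k^{\alpha+o(1)}$;
- both $\operatorname{diam}_RP_k$ and $R(o,P_k^c)$ equal $\ell_k^{\zeta/2+o(1)}$.

This proves the resistance assertion.

**The walk.** The remaining argument is standard for strongly recurrent graphs; compare [BCK]. Let $G_n=\sum_{i\le n}p_i$. Some $y\in P_k$ satisfies $G_n(o,y)/\deg y\le(n+1)/V_k$. Stopping at $y$ and using reversibility,
$$G_n(o,o)\le\deg(o)\big(\operatorname{diam}_RP_k+(n+1)/V_k\big).$$
Optimising over $k$ gives $G_n(o,o)\le n^{\zeta/(2\alpha+\zeta)+o(1)}$. Since $p_{2n}(o,o)$ is non-increasing, this proves the upper bound on the return probability.

The exit time $T_k$ from $P_k$ satisfies
$$\mathbb ET_k\le V_kR(o,P_k^c),\qquad \mathbb P(T_k\le n)\le\frac{G_n(o,o)}{\deg(o)\,R(o,P_k^c)}.$$
The second bound follows by decomposing at the last visit to $o$ before $T_k$. Borel–Cantelli gives $T_k=\ell_k^{\alpha+\zeta/2+o(1)}$ almost surely, which is the displacement assertion.

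Finally, Cauchy–Schwarz gives
$$p_{2n}(o,o)\ge\deg(o)\,\mathbb P(T_k>n)^2/V_k.$$
Choose $k$ with $\ell_k^{\alpha+\zeta/2}=n^{1+\varepsilon+o(1)}$ and let $\varepsilon\to0$. This gives the matching lower bound. ∎
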